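# Fair copies of bounded-degree graphs: a proof of Alon's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Colour the edges of $K_n$ arbitrarily, with any number of colours. We prove that every graph with at most $n$ vertices and maximum degree $\Delta$ has a copy in which every colour count is within $O(\Delta^2)$ of its expectation in a random copy. This proves Alon's fair representation conjecture. For trees and planar graphs, and in the bipartite version of the conjecture, we obtain the optimal error $O(\Delta)$. In general the error can be $\Omega(\Delta^{6/5})$. For spanning graphs without isolated vertices we also show that the colour counts can be prescribed, up to a constant error, anywhere in a constant-factor homothet of their convex hull. The upper bounds come from an extension of the recently proved Komlós conjecture to sums of local functions of a permutation.

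## 1. Introduction

Let the edges of $K_n$ be partitioned into colour classes $E_1,\dots,E_k$. The *profile* of a subgraph $H'$ is
$$\operatorname{pr}(H')=\big(|E(H')\cap E_i|\big)_{i=1}^k .$$
A uniformly random copy of a graph $H$ has expected profile
$$\mu=\frac{e(H)}{\binom n2}\,\big(|E_1|,\dots,|E_k|\big).$$

Hollom, Lichev, Mond and Portier [6] studied which profiles occur. For bounded-degree $H$ and nearly balanced 2-colourings, they determined the attainable profiles in a window of linear length around $\mu$. They asked for a version with more colours, and described the general many-colour problem as widely open. A strong form of that problem had been conjectured by Alon.

**Conjecture (Alon [2, Section 2]).** For every $\Delta$ there is $c(\Delta)$ with the following property. For every graph $H$ with at most $n$ vertices and maximum degree at most $\Delta$, and every edge-colouring of $K_n$, some copy $H'$ of $H$ satisfies $\|\operatorname{pr}(H')-\mu\|_\infty\le c(\Delta)$.

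The point is that the error depends on neither $n$ nor $k$. Alon also proposed the analogous statement for $K_{n,n}$, and observed that $c(\Delta)=\Omega(\Delta)$. From now on $c(\Delta)$ denotes the best possible constant.

### Previous results

Aharoni, Alon, Berger, Chudnovsky, Kotlar, Loebl and Ziv [1] treated perfect matchings of $K_{n,n}$ with at most three colours. Alon [2] obtained errors exponential in $k$ for perfect matchings, Hamilton cycles and $F$-factors. Balanced colourings were studied by Pardey and Rautenbach [9] and by Banerjee and Hollom [3], among others.

The best general bounds are due to Hogan, Scott and Tsarev [5]. They find copies for which $\|\operatorname{pr}(H')-\mu\|_1$ is

- $O(k^2)$ for perfect matchings, proving a conjecture from [9];
- $O(\Delta k^2)$ for forests;
- $O(\Delta^2k^2\sqrt{\log 2\Delta})$ in general.

To my knowledge, no bound on $\|\operatorname{pr}(H')-\mu\|_\infty$ independent of $n$ and $k$ was known, even for perfect matchings.

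### New results

**Theorem 1.** There is an absolute constant $C$ such that the following hold for every graph $H$ of maximum degree $\Delta$ and any number of colours.

(a) If $H$ is $d$-degenerate and has at most $n$ vertices, then every edge-colouring of $K_n$ contains a copy $H'$ with
$$\|\operatorname{pr}(H')-\mu\|_\infty\le Cd\Delta .$$
In particular, Alon's conjecture holds with $c(\Delta)\le C\Delta^2$.

(b) If $H$ is bipartite with at most $n$ vertices on each side, then every edge-colouring of $K_{n,n}$ contains a copy in which each colour $i$ appears $e(H)|E_i|/n^2\pm C\Delta$ times.

For trees and planar graphs, (a) gives $O(\Delta)$. Alon's example shows that this is optimal: colour two halves of $K_n$ red and blue, and the edges between them green. Then every star misses red or blue. Part (b) is also optimal: halve both sides and give the four resulting blocks different colours. Then every star misses two colours.

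Summing over the colours improves the three bounds of [5] to $O(k)$, $O(\Delta k)$ and $O(\Delta^2k)$. For general colourings the linear dependence on $k$ is best possible, since $k-1$ coordinates of $\mu$ may be close to $1/2$.

In contrast with the bipartite case, the error in $K_n$ is not linear in $\Delta$.

**Theorem 2.** $c(\Delta)=\Omega(\Delta^{6/5})$.

We next turn to profiles other than $\mu$. As shown in [6], with four colours there can be hidden linear relations between the colour counts. A many-colour statement must allow for such obstructions, and they are recorded by the convex hull of all profiles. We show that, up to a constant dilation and a constant error, there are no others.

**Theorem 3.** For every $\Delta$ there are $\alpha,C'>0$ with the following property. Let $H$ be an $n$-vertex graph with maximum degree at most $\Delta$ and no isolated vertices. Colour the edges of $K_n$ with any number of colours, and let $P$ be the convex hull of the profiles of all copies of $H$. Then for every $z\in\mu+\alpha(P-\mu)$, some copy $H'$ satisfies $\|\operatorname{pr}(H')-z\|_\infty\le C'$.

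This answers the many-colour question of [6] for complete host graphs, up to an additive constant. It does not determine the exact congruence conditions, as [6] does for two colours.

### A Komlós theorem for bijections

Let $\mathcal E$ be a finite family of subsets of a set $V$, with repetitions allowed. It has *rank* at most $r$ if every member has size at most $r$. It has *degree* at most $\Delta$ if every element lies in at most $\Delta$ members. It is *$d$-sparse* if, for every $U\subseteq V$, at most $d|U|$ pairs of elements of $U$ lie in a common member. Here $r,\Delta,d$ are positive integers, and one can always take $d=r\Delta$.

**Theorem 4.** Let $|V|=|W|=n$, and let $\mathcal E$ be a $d$-sparse family on $V$ of rank at most $r$ and degree at most $\Delta$. For $e\in\mathcal E$, let $f_e:W^e\to\mathbb R^k$ take values in the Euclidean unit ball. For a map $\phi:V\to W$, put
$$\Phi(\phi)=\sum_{e\in\mathcal E}f_e(\phi|_e).$$
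Then there is a bijection $\pi:V\to W$ with
$$\|\Phi(\pi)-\mathbb E\Phi\|_\infty=O_r(d\Delta).$$
The expectation may be taken over a uniformly random map or over a uniformly random bijection.

Theorem 4 also gives Alon's conjecture for $r$-uniform hypergraphs, with error $O_r(\Delta^2)$. If colour classes may overlap, with each edge in at most $t$ of them, it gives Theorem 1(a) with error $O(d\Delta\sqrt t)$.

Our one substantial external input is the Komlós conjecture. It was proved by Guo, Fang and Lu [4], and an elementary proof was given by Karingula and Lovett [7].

**Komlós theorem [4, 7].** If $v_1,\dots,v_m\in\mathbb R^k$ satisfy $\|v_i\|_2\le1$, then there are signs $\varepsilon_i\in\{-1,1\}$ with $\|\sum_i\varepsilon_iv_i\|_\infty\le K$, where $K=36$.

Up to the constant, this statement is itself a rank-one case of Theorem 4. Take $f_{\{a\}}(b)=\sigma(b)v_a$, where $\sigma$ is a balanced signing of $W$.

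To prove Theorem 4 we repeatedly split $V$ and $W$ into corresponding blocks, until all blocks are singletons. There are about $\log n$ rounds, so a constant error per round would be too much. When the blocks have size $s$, we first split the blocks of $W$ so that each element of $V$ has influence only $O(\Delta s^{-1/4})$. We then split the blocks of $V$ using the Komlós theorem. The errors form a convergent series.

## 2. Rounding independent bits

The first lemma is the rounding argument of Lovász, Spencer and Vesztergombi [8].

**Lemma 5.** Let $I$ be finite, let $p\in[0,1]^I$, and let $\|v_i\|_2\le L$ for all $i\in I$. Then some $x\in\{0,1\}^I$ satisfies $\|\sum_i(x_i-p_i)v_i\|_\infty\le KL$.

*Proof.* Suppose that all $p_i$ are multiples of $2^{-t}$, where $t\ge 1$. Apply the Komlós theorem to those $v_i$ for which $2^tp_i$ is odd, and replace each such $p_i$ by $p_i+\varepsilon_i2^{-t}$. All coordinates are now multiples of $2^{-(t-1)}$ in $[0,1]$, and $\sum p_iv_i$ has moved by at most $2^{-t}KL$ in the maximum norm. Iterate. The general case follows by approximation, since $\{0,1\}^I$ is finite. ∎

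The next lemma linearises by treating one independent set at a time, a device also used in [5].

**Lemma 6.** Let $F=\sum_tF_t:\{0,1\}^I\to\mathbb R^k$, where $F_t$ depends only on the bits in $I_t\subseteq I$. Suppose that
$$\sum_{t:\,i\in I_t}\max_x\|F_t(x)\|_2\le L\qquad\text{for every }i\in I.$$
Suppose also that $I$ is partitioned into $\chi$ classes, each meeting every $I_t$ in at most one element. Then, for any product measure on $\{0,1\}^I$, some $x$ satisfies $\|F(x)-\mathbb EF\|_\infty\le2K\chi L$.

*Proof.* Fix the classes one at a time. With the earlier classes fixed and the later ones averaged out, each $F_t$ depends on at most one bit of the current class. So $F$ becomes an affine function of these bits, with coefficient vectors of Euclidean norm at most $2L$. By Lemma 5, we can fix these bits while moving the average by at most $2KL$. ∎

If every $I_t$ has bounded size and every bit lies in boundedly many $I_t$, then greedy colouring gives a bounded $\chi$.

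## 3. Proof of Theorem 4

In this section, implicit constants depend only on $r$.

### 3.1. Splitting one set at random

Let $|B|=s$, and let $p\in[1/3,2/3]$ be such that $ps$ is an integer. For $B'\subseteq B$, define
$$\psi(b)=\begin{cases}1/p,&b\in B',\\-1/(1-p),&b\in B\setminus B'.\end{cases}\tag{1}$$
Thus $|\psi|\le3$.

**Lemma 7.** There is a distribution on the subsets $B'\subseteq B$ of size $ps$ with the following property. For every $1\le m\le r$ and every $G:B^m\to\mathbb R^k$ with values in the Euclidean unit ball,
$$\mathbb E\,\Big\|s^{-m}\sum_{b\in B^m}G(b)\,\psi(b_1)\cdots\psi(b_m)\Big\|_2^4=O(s^{-2}).$$

*Proof.* First include each element in $B'$ independently with probability $p$. The values of $\psi$ are then independent and have mean zero. Expand the fourth power of the norm as $s^{-4m}$ times a sum over $B^{4m}$. A tuple in which some element occurs exactly once contributes zero in expectation. There are $O(s^{2m})$ other tuples, each contributing $O(1)$. So the fourth moment is $O(s^{-2m})$.

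Now add or remove $D=\big||B'|-ps\big|$ elements, by any fixed rule, to make the size exactly $ps$. This changes at most $mDs^{m-1}$ summands, so the vector moves by $O(D/s)$ in Euclidean norm. Since $\mathbb ED^4=O(s^2)$, the lemma follows. ∎

### 3.2. States

Append to each $f_e$ an extra coordinate, equal to $1$ if its argument is not injective and to $0$ otherwise. We keep the notation $f_e$ and $\Phi$. Now $\|f_e\|_2\le\sqrt2$.

A *state* $\mathcal P$ consists of partitions $V=\bigcup_jA_j$ and $W=\bigcup_jB_j$ with $|A_j|=|B_j|\ge1$. We call $(A_j,B_j)$ a *block*, of size $|A_j|$. Let $\phi$ be the random map that sends each $a\in A_j$ independently to a uniform element of $B_j$, and put
$$M(\mathcal P)=\mathbb E\,\Phi(\phi).$$
The extra coordinate of $M(\mathcal P)$ is
$$\Psi(\mathcal P)=\sum_{e\in\mathcal E}\mathbb P(\phi\text{ is not injective on }e).$$

**Lemma 8.** Let $J$ index some blocks of $\mathcal P$, all of the same size $s$. Let $p\in[1/3,2/3]$ be such that $ps$ is an integer. Assume that $|J|=1$ or $p=1/2$. Then each block in $J$ can be split into blocks of sizes $ps$ and $(1-p)s$ so that the new state $\mathcal P'$ satisfies
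$$\|M(\mathcal P')-M(\mathcal P)\|_\infty=O\big(s^{-1/4}(d\Delta+\Psi(\mathcal P))\big).$$

*Proof.* Write $U=\bigcup_{j\in J}A_j$ and $\Psi=\Psi(\mathcal P)$, and let $\phi$ be the random map of $\mathcal P$.

**Step 1: expansion.** Suppose that subsets $B'_j\subseteq B_j$ of size $ps$ have been chosen for $j\in J$. Define $\psi$ on each $B_j$ by (1). For $e\in\mathcal E$ and $S\subseteq e\cap U$, let
$$z_{e,S}=\mathbb E\Big[f_e(\phi|_e)\prod_{a\in S}\psi(\phi(a))\Big].$$
Then $\|z_{e,S}\|_2=O(1)$, and $z_{e,S}$ depends only on those $B'_j$ for which $A_j$ meets $S$. For $x\in\{0,1\}^U$, put
$$F(x)=\sum_{e}\sum_{S\subseteq e\cap U}z_{e,S}\prod_{a\in S}(x_a-p).$$
The terms with $S=\emptyset$ sum to $M(\mathcal P)$.

Call $x$ *feasible* if it has exactly $ps$ ones in each $A_j$ with $j\in J$. A feasible $x$ defines a state $\mathcal P'$: assign the ones of $A_j$ to $B_j'$ and the zeros to $B_j\setminus B_j'$. For $a\in U$, the new distribution of the image of $a$ has density $1+(x_a-p)\psi$ with respect to the old one. Multiplying these densities and expanding gives
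$$M(\mathcal P')=F(x).\tag{2}$$

**Step 2: splitting the sets $B_j$.** Let $N_j$ be the number of $e\in\mathcal E$ with $|e\cap A_j|\ge2$. Each such $e$ contributes at least $1/s$ to $\Psi$, and is counted for at most $r$ indices $j$. Hence
$$\sum_{j\in J}N_j\le rs\Psi.\tag{3}$$

Suppose that $S$ meets $A_j$, that $B_j'$ is drawn as in Lemma 7, and that all other splits are fixed. Conditioning on the images of $S\cap A_j$ expresses $z_{e,S}$ in the form of Lemma 7, with $\|G\|_2=O(1)$ and $G$ independent of $B_j'$. Therefore
$$\mathbb E_{B_j'}\|z_{e,S}\|_2^4=O(s^{-2}).\tag{4}$$

The quantity
$$R_j=\sum_e\ \sum_{S\subseteq e\cap A_j,\ |S|\ge2}\|z_{e,S}\|_2$$
depends only on $B_j'$. By (4), its mean is $O(N_js^{-1/2})$. Call $B_j'$ *admissible* if $R_j$ is at most twice this mean. By Markov's inequality, a random $B_j'$ is admissible with probability at least $1/2$.

Among all choices of admissible sets $(B_j')_{j\in J}$, fix one that minimises
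$$\sum_e\sum_{S\ne\emptyset}\|z_{e,S}\|_2^4 .$$
Admissibility and (3) give
$$\sum_{j\in J}R_j=O(s^{1/2}\Psi).\tag{5}$$

Now resample a single $B_j'$ from the distribution of Lemma 7, conditioned on being admissible. This cannot decrease the minimised sum. It affects only the terms in which $S$ meets $A_j$, and there are at most $2^rs\Delta$ of these. Conditioning at most doubles the expectations in (4). Thus our fixed choice satisfies
$$\sum_{(e,S):\,S\cap A_j\ne\emptyset}\|z_{e,S}\|_2^4=O(\Delta/s)\qquad\text{for every }j\in J.$$
For each $a\in U$ there are at most $2^r\Delta$ pairs $(e,S)$ with $a\in S$. By Hölder's inequality,
$$\sum_{(e,S):\,a\in S}\|z_{e,S}\|_2\le(2^r\Delta)^{3/4}\,O(\Delta/s)^{1/4}\le L,\qquad L:=C_r\Delta s^{-1/4},\tag{6}$$
for a suitable constant $C_r>0$.

**Step 3: splitting $A_j$ when $|J|=1$.** Let the bits $x_a$ be independent with mean $p$, so that $\mathbb EF=M(\mathcal P)$. Join two elements of $U$ if they lie in a common member of $\mathcal E$. By sparsity this graph is $2d$-degenerate, and hence $(2d+1)$-colourable.

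Apply Lemma 6 to the function $x\mapsto(F(x),\,L\sum_ax_a)$, using (6). We obtain $x$ with
$$\|F(x)-M(\mathcal P)\|_\infty=O(dL),\qquad\Big|\sum_ax_a-ps\Big|=O(d).$$
Flip $O(d)$ bits to make $x$ feasible. By (6), each flip moves $F$ by at most $L$. By (2), this proves the lemma when $|J|=1$.

**Step 4: splitting the sets $A_j$ when $p=1/2$.** Here $s$ is even. Given a partition of each $A_j$ into pairs, toss an independent fair coin for each pair to decide which of its two elements has $x_a=1$. Every outcome is feasible. The product $\prod_{a\in S}(x_a-\frac12)$ has mean zero unless $S$ is a union of pairs. Consequently
$$\|\mathbb EF-M(\mathcal P)\|_\infty\le\sum_{(e,S):\ S\ne\emptyset\text{ is a union of pairs}}\|z_{e,S}\|_2.\tag{7}$$

Choose the pairings of the sets $A_j$ independently and uniformly. If $S$ meets $A_j$, then $S\cap A_j$ is a union of pairs with probability at most $(r-1)/(s-1)\le 2r/s$. This probability is zero if $|S\cap A_j|=1$. We can now bound the mean of the right-hand side of (7).

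- Sets $S$ inside one block contribute at most $(2r/s)\sum_jR_j=O(s^{-1/2}\Psi)$, by (5).
- Sets $S$ meeting at least two blocks contribute $O(s^{-2}\sum_jN_j)=O(s^{-1}\Psi)$, by (3).

So we may fix pairings for which (7) is $O(s^{-1/2}\Psi)$.

Join two pairs if some member of $\mathcal E$ meets both. Any $t$ pairs span at most $2dt$ edges of this graph, so it is $(4d+1)$-colourable. By (6), the terms of $F$ involving any one coin have total norm at most $2L$. Lemma 6 gives an outcome $x$ with $\|F(x)-\mathbb EF\|_\infty=O(dL)$. Together with (2) and (7), this proves the lemma. ∎

### 3.3. Iteration

Start from the state $\mathcal P_0$ with the single block $(V,W)$. Then $M(\mathcal P_0)$ is the mean of $\Phi$ over a uniformly random map, and
$$\Psi(\mathcal P_0)\le\frac1n\sum_e\binom{|e|}2\le r\Delta .$$
We apply Lemma 8 in two phases.

In the first phase, at most one block has a size $s$ that is not a power of two. While such a block exists, split off from it a block whose size is a power of two in $(s/3,2s/3]$. This uses the case $|J|=1$. The remaining block has size less than $2s/3$.

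In the second phase, all sizes are powers of two. Repeatedly halve all blocks of the largest size, using the case $p=1/2$, until all blocks are singletons.

Let $\mathcal P_0,\mathcal P_1,\dots$ be the resulting states, and let $s_i$ be the size of the blocks split in $\mathcal P_i$. In each phase these sizes decrease geometrically, so $\sum_is_i^{-1/4}=O(1)$. Put
$$y_i=d\Delta+\Psi(\mathcal P_0)+\|M(\mathcal P_i)-M(\mathcal P_0)\|_\infty .$$
Since $\Psi$ is a coordinate of $M$, we have $d\Delta+\Psi(\mathcal P_i)\le y_i$. Lemma 8 therefore gives
$$y_{i+1}\le\big(1+O(s_i^{-1/4})\big)\,y_i .$$
Hence $y_i=O(y_0)=O(d\Delta)$ for all $i$. The final state is a bijection $\pi$, and its value of $M$ is $\Phi(\pi)$. This proves Theorem 4 for the mean over a random map.

Conditioned on being injective on $e$, a uniformly random map has the same distribution on $e$ as a uniformly random bijection. So the two means differ by $O(\Psi(\mathcal P_0))=O(\Delta)$. This completes the proof of Theorem 4. ∎

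## 4. Proof of Theorem 1

Let $h(b,b')\in\mathbb R^k$ be the standard basis vector of the colour of the edge $bb'$, and put $h(b,b)=0$.

For (a), add isolated vertices so that $H$ has exactly $n$ vertices. The family $\mathcal E=E(H)$ has rank $2$, has degree $\Delta$ and is $d$-sparse. Apply Theorem 4 with $f_{aa'}=h$. For a bijection $\pi$ we have $\Phi(\pi)=\operatorname{pr}(\pi(H))$, and the mean over bijections is $\mu$.

For (b), pad both sides of $H$ to size $n$ and apply Theorem 4 twice, with $r=d=1$. First embed the left side. For each edge $aa'$ with $a$ on the left, use the set $\{a\}$ and the function $b\mapsto\frac1n\sum_{b'}h(b,b')$, where $b'$ ranges over the right side of $K_{n,n}$. Call the resulting bijection $\pi_1$. Then embed the right side, using the set $\{a'\}$ and the function $b'\mapsto h(\pi_1(a),b')$.

The mean in the first application is the required profile. The mean in the second is the value attained in the first. So the total error is $O(\Delta)$. ∎

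## 5. Proof of Theorem 2

Let $q$ be a large prime and let $N=q^5$. We colour the complete graph on $W_1\cup W_2$. Here $W_1$ is the set of the $N$ polynomials of degree at most $4$ over $\mathbb F_q$. The set $W_2$ consists of $N$ further vertices, divided into classes $C_x$ ($x\in\mathbb F_q$) of size $q^4$.

- An edge $ff'$ inside $W_1$ gets colour $j(f,f')=|\{x:f(x)=f'(x)\}|\in\{0,\dots,4\}$.
- An edge between $f\in W_1$ and a vertex of $C_x$ gets colour $(x,f(x))$.
- All edges inside $W_2$ get one further colour.

Let $H=K_N$, and put $\rho=\binom N2/\binom{2N}2=\frac14+o(1)$. Suppose that a copy of $H$, with vertex set $X$, has error at most $E=q^6/100$ in every colour. The colours $(x,y)$ will force $X\cap W_1$ to be more evenly distributed than a random set, and the colours $0,\dots,4$ will detect this.

For $Y\subseteq W_1$, let $n_{xy}(Y)$ be the number of $f\in Y$ with $f(x)=y$. Define
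$$Q(Y)=\sum_{x,y\in\mathbb F_q}\Big(n_{xy}(Y)-\frac{|Y|}q\Big)^2,\qquad Z(Y)=\sum_{\{f,f'\}\in\binom Y2}\big(j(f,f')-1\big).$$
We have $\sum_{x,y}n_{xy}(Y)=q|Y|$ and $\sum_{x,y}n_{xy}(Y)^2=Q(Y)+|Y|^2$. Double counting the agreements between polynomials gives
$$2Z(Y)=\sum_{x,y}n_{xy}(Y)\big(n_{xy}(Y)-1\big)-|Y|(|Y|-1)=Q(Y)-(q-1)|Y|.\tag{8}$$

Now take $Y=X\cap W_1$. The colours $0,\dots,4$ give $\big|\binom{|Y|}2-\rho\binom N2\big|\le5E$, so $|Y|=(\frac12+o(1))N$. They also give
$$|Z(Y)-\rho Z(W_1)|\le\sum_{j=0}^4|j-1|\,E=7E .$$
Since $Q(W_1)=0$, equation (8) yields
$$Q(Y)\ge(q-1)(|Y|-\rho N)-14E=(0.11+o(1))\,q^6.\tag{9}$$

On the other hand, let $t_x=|X\cap C_x|$. Colour $(x,y)$ has $q^8$ edges in total, so
$$|t_x\,n_{xy}(Y)-\rho q^8|\le E .$$
As $n_{xy}(Y)\le q^4$, this forces $t_x\ge q^4/6$ for large $q$. For fixed $x$, the numbers $n_{xy}(Y)$ therefore differ from one another by at most $2E/t_x\le0.12\,q^2$. Their average is $|Y|/q$, so
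$$Q(Y)\le q^2(0.12\,q^2)^2=0.0144\,q^6 .$$
This contradicts (9).

Thus $c(q^5-1)\ge q^6/100$ for all large primes $q$. Since $c$ is nondecreasing, Bertrand's postulate completes the proof. ∎

## 6. Proof of Theorem 3

### 6.1. Two further rounding lemmas

**Lemma 9.** In the setting of Theorem 4, let $W$ be partitioned into nonempty classes $W_1,\dots,W_T$. For each $a\in V$, let $\lambda_a$ be a probability distribution on $W$ that is constant on each class. Suppose that $\sum_a\lambda_a(b)=1$ for every $b\in W$. Let $\phi$ be the random map with independent values $\phi(a)\sim\lambda_a$. Then some bijection $\pi$ satisfies
$$\|\Phi(\pi)-\mathbb E\Phi(\phi)\|_\infty=O_{r,\Delta,T}(1).$$

*Proof.* Generate $\phi(a)$ by first choosing a class $t(a)$, using at most $T$ independent biased bits, and then choosing a uniform element of that class. Consider the mean of $\Phi$ given all the $t(a)$, together with the $T$ counts $|\{a:t(a)=t\}|$. The counts have means $|W_t|$.

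This vector-valued function of the bits satisfies the hypotheses of Lemma 6 with $\chi,L=O_{r,\Delta,T}(1)$. So we can fix all the $t(a)$ with bounded error. After changing boundedly many of them, at a further bounded cost, the counts are exactly $|W_t|$.

Now treat the classes in turn. For class $t$, apply Theorem 4 to $\{a:t(a)=t\}$ and $W_t$, with the earlier classes fixed and the later ones averaged out. Each of these $T$ steps has bounded error. ∎

**Lemma 10.** There is an absolute constant $\gamma\in(0,1)$ with the following property. Let $I$ be a finite set of items. Suppose that each item $i$ has a set $Z_i\subseteq W$ of size $1$ or $2$, a weight $\omega_i\ge0$, and a vector $v_i$ with $\|v_i\|_2\le1$. Suppose that $\sum_{i:\,b\in Z_i}\omega_i\le\gamma$ for every $b\in W$. Then there is $I'\subseteq I$ whose sets $Z_i$ are pairwise disjoint and for which
$$\Big\|\sum_{i\in I'}v_i-\sum_{i\in I}\omega_iv_i\Big\|_\infty=O(1).$$

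*Proof.* Put $D=2K+1$ and $\gamma=1/(8D)$. Apply Lemma 5 to the vectors $(v_i,\mathbf 1_{Z_i})$, with $p_i=\omega_i/\gamma$. This gives $I_1\subseteq I$ such that every $b$ lies in at most $D$ of its sets, and
$$\Big\|\gamma\sum_{i\in I_1}v_i-\sum_{i\in I}\omega_iv_i\Big\|_\infty\le2K\gamma .$$

Mark each item of $I_1$ independently with probability $1/(4D)$. Call an item *isolated* if it is marked and no other item meeting it is marked. Each item meets fewer than $2D$ others, so item $i$ is isolated with some probability $q_i\ge\gamma$. Using one more independent bit, keep an isolated item $i$ with probability $\gamma/q_i$.

The kept items are always pairwise disjoint, and the sum of their vectors has mean $\gamma\sum_{i\in I_1}v_i$. Whether an item is kept depends on $O(1)$ bits, and each bit affects $O(1)$ items. Lemma 6 finishes the proof. ∎

### 6.2. The construction

Implicit constants now depend only on $\Delta$, and vector errors are measured in the maximum norm. By increasing $C'$, we may assume that $n$ is large.

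If $n$ is odd, add an isolated vertex to $H$ and an arbitrarily coloured vertex to $K_n$. This moves $\mu$ by $O(1)$ and can only enlarge $P$. Exchanging two vertices turns a copy in $K_{n+1}$ into a copy in $K_n$, at cost $O(1)$. So it suffices to treat graphs with $n$ even and $m=e(H)\ge n/3$, now allowing isolated vertices.

Let $V=V(H)$ and $W=V(K_n)$, and let $n_i$ be the number of vertices of degree $i$ in $H$. Choose $d_1,d_2$ such that at least $m/\Delta^2$ edges have ends of degrees $d_1$ and $d_2$. Call these edges *typical*, and put $\sigma=d_1+d_2$.

Fix $y\in P$. We will find a copy with profile $\mu+\alpha(y-\mu)+O(1)$.

**Step 1: decomposing the profile.** With $h$ as in Section 4, use the Hoeffding decomposition
$$\bar h=\frac1{n^2}\sum_{b,b'}h(b,b'),\qquad g(b)=\frac1n\sum_{b'}h(b,b')-\bar h,$$
$$w(b,b')=h(b,b')-\bar h-g(b)-g(b').$$
These vectors have bounded Euclidean norm. They satisfy $\sum_bg(b)=0$, and $\sum_{b'}w(b,b')=0$ for every $b$. Also $\mu=m\bar h+O(1)$. For every map $\phi:V\to W$,
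$$\Phi(\phi):=\sum_{aa'\in E(H)}h(\phi(a),\phi(a'))=m\bar h+\sum_a\deg(a)\,g(\phi(a))+\sum_{aa'\in E(H)}w(\phi(a),\phi(a')).\tag{10}$$

Write $y$ as the mean profile of some distribution on embeddings of $H$. Let $Y_i(b)$ be the probability that $b$ is the image of a vertex of degree $i$. Let $\omega(bb')$ be the probability that $bb'$ is the image of an edge. Since $\sum_iY_i(b)=1$ and $\sum_bg(b)=0$, equation (10) gives
$$y-m\bar h=\sum_{i,b}Y_i(b)\Big(i-\frac\sigma2\Big)g(b)+\sum_{bb'\in E(K_n)}\omega(bb')\,w(b,b').$$

**Step 2: pairing the vertices of $K_n$.** Put $\beta=\gamma/(\Delta+1)$. Apply Lemma 10, after rescaling the vectors by a constant, to the following items.

- For each $b\in W$ and $0\le i\le\Delta$, take the set $\{b\}$ with weight $\beta Y_i(b)$ and vector $(i-\sigma/2)g(b)$.
- For each edge $bb'$, take the set $\{b,b'\}$ with weight $\beta\omega(bb')$ and vector $w(b,b')$.

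Append $\Delta+1$ coordinates, the $i$th of which counts the items of the first kind with index $i$. The total weight at each vertex is at most $\beta(1+\Delta)=\gamma$, as required.

We obtain disjoint sets $S_0,\dots,S_\Delta\subseteq W$ and a matching $M_*$ avoiding them, such that $|S_i|\le n_i+C_0$ for some $C_0=C_0(\Delta)\ge1$, and
$$\sum_i\Big(i-\frac\sigma2\Big)\sum_{b\in S_i}g(b)+\sum_{bb'\in M_*}w(b,b')=\beta(y-m\bar h)+O(1).\tag{11}$$
By discarding at most one vertex from each $S_i$, we may assume that all $|S_i|$ are even. Let $M_i$ be a perfect matching of $S_i$, and let $M_\circ$ be a perfect matching of the vertices not yet used. This partitions $W$ into $n/2$ *host pairs*, in at most $\Delta+3$ classes $M_t$. We ignore empty classes.

**Step 3: pairing the vertices of $H$.** Let $\theta\in(0,1/C_0)$ be sufficiently small in terms of $\Delta$. Put
$$u_t=\lfloor\theta|M_t|\rfloor\quad(t\in\{*,0,\dots,\Delta\}),\qquad u_\circ=0,\qquad u=\sum_tu_t,\qquad v=\lceil\theta n/2\rceil .$$
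Then $u_i\le\theta n_i$ for $0\le i\le\Delta$. Indeed, if $n_i\ge C_0$ then $|M_i|\le n_i$, and otherwise $u_i=0$.

We partition $V$ into pairs, called *slots*. The following slots are *special*:

- $u_i$ slots of type $i$, for each $0\le i\le\Delta$, each consisting of two nonadjacent vertices of degree $i$;
- $u_*$ slots of type $*$, each a typical edge;
- $v$ *buffer* slots, each consisting of two nonadjacent vertices of degrees $d_1$ and $d_2$.

We require that no edge of $H$ joins two different special slots.

These slots can be chosen greedily, always avoiding the closed neighbourhoods of earlier choices. First choose $2u_i$ vertices of degree $i$ for each $i$, in increasing order of $n_i$. While degree $i$ is being treated, at most $2\theta(\Delta+1)^2n_i$ vertices are excluded, so this is possible for small $\theta$. Next choose $u_*+2v$ typical edges. At most $6\theta n$ vertices are chosen in total, and each excludes at most $\Delta(\Delta+1)$ edges. There are at least $n/(3\Delta^2)$ typical edges, so this is also possible for small $\theta$. Use $u_*$ of these edges as slots. Group the others in twos, and form a buffer slot from one suitable end of each.

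Pair the remaining vertices into *ordinary* slots, choosing nonadjacent pairs for as long as possible. The vertices then left over form a clique, so only $O(1)$ ordinary slots are edges.

**Step 4: a random map with the right mean.** Each slot independently chooses a host pair, as follows.

- An ordinary slot chooses uniformly among all host pairs.
- A slot of type $t$ chooses uniformly from $M_t$.
- A buffer slot chooses any given pair of $M_t$ with probability
$$\frac1v\Big(\frac{u+v}{n/2}-\frac{u_t}{|M_t|}\Big).$$

The last probabilities sum to $1$. They are nonnegative because $v/(n/2)\ge\theta\ge u_t/|M_t|$. The expected number of slots choosing a given pair of $M_t$ is
$$\frac{n/2-u-v}{n/2}+\frac{u_t}{|M_t|}+\Big(\frac{u+v}{n/2}-\frac{u_t}{|M_t|}\Big)=1 .$$
Map each slot onto its chosen pair, with the orientation decided by an independent fair coin. Call the resulting map $\phi:V\to W$.

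We compute the mean of (10), starting with the terms involving $g$. Ordinary slots contribute zero. Let $\Gamma_t$ be $u_t/|M_t|$ times the sum of $g$ over the vertices covered by $M_t$. The slots of type $i$ contribute $i\Gamma_i$. The slots of type $*$ contribute $\frac\sigma2\Gamma_*$. The buffer slots contribute $-\frac\sigma2\sum_t\Gamma_t$. The total is
$$\sum_{i=0}^\Delta\Big(i-\frac\sigma2\Big)\Gamma_i=\theta\sum_{i=0}^\Delta\Big(i-\frac\sigma2\Big)\sum_{b\in S_i}g(b)+O(1).$$

Now consider the terms involving $w$. An edge between two different slots has an end in an ordinary slot. The image of that end is uniform on $W$ and independent of the image of the other end, so the edge contributes zero. Edges inside ordinary slots contribute $O(1)$ in total. The slots of type $*$ contribute $\theta\sum_{bb'\in M_*}w(b,b')+O(1)$.

Put $\alpha=\theta\beta$, which depends only on $\Delta$. By (11),
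$$\mathbb E\Phi(\phi)=m\bar h+\alpha(y-m\bar h)+O(1)=\mu+\alpha(y-\mu)+O(1).$$

**Step 5: rounding.** Averaged over the orientations, $\Phi$ is a function of the map from slots to host pairs. It has the form required in Theorem 4, with rank at most $2$ and degree at most $2\Delta$. Lemma 9, applied with the classes $M_t$, gives a bijection from slots to host pairs with error $O(1)$. Lemma 6 then fixes the orientations with a further error $O(1)$.

The result is a bijection $V\to W$, and the corresponding copy of $H$ has profile $\mu+\alpha(y-\mu)+O(1)$. ∎

## 7. Remaining questions

We have shown that $\Omega(\Delta^{6/5})\le c(\Delta)\le O(\Delta^2)$, and the correct exponent remains open. For perfect matchings of $K_{n,n}$, Theorem 1(b) gives an absolute constant. It does not give the error less than $2$ that is recorded in [2] as a conjecture of [1].
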